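\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}

\title{Supersingular Surfaces without Uniruled Symmetric Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shioda conjectured that a simply connected supersingular surface is
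unirational. Church has found a counterexample. We show that the conjecture
cannot be repaired by passing to symmetric powers: in every positive
characteristic there is a simply connected supersingular surface none of whose
symmetric powers is uniruled. The surface may be taken to be elliptic with
$p_g=0$, or of general type. The obstruction is a class of slope zero on an
abelian cover of a component of a degeneration.

In odd characteristic, we also show that twisting a unirational elliptic
surface by an element of its Tate--Shafarevich group can destroy the
uniruledness of arbitrarily many symmetric powers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth projective surface over an algebraically closed field of
characteristic $p>0$ is \emph{supersingular}, in the sense of Shioda, when its
Picard number $\rho$ equals its second Betti number $b_2$. Shioda \cite{Sh74}
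proved that unirational surfaces have this property. In 1977 he conjectured the
converse for simply connected surfaces (see \cite{Sh77a,Sh77b}). For K3 surfaces
the conjecture is also associated with Artin, Rudakov, and Shafarevich, and Zou
\cite{Zou} has recently proved it when the Artin invariant is at most nine. In
general it is false: Church \cite{Church} has constructed a product-quotient
surface over $\overline{\bF}_p$ which is simply connected and supersingular, but
not unirational.

In this paper we ask whether the conjecture survives on symmetric powers.
Bloch's conjecture, in its characteristic $p$ form, predicts that all points of
a simply connected supersingular surface $X$ are rationally equivalent. Rational
equivalences are realized by rational curves on the varieties
$\Sym^nX=X^n/\mathfrak S_n$ (see \cite{Mumford}). One might therefore hope that
$\Sym^nX$ is unirational, or at least uniruled, for some $n$.

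In characteristic zero nothing would be gained in this way, because a
pluricanonical form on a surface induces one on each of its Hilbert schemes of
points. Characteristic $p$ is different. A supersingular abelian surface $A$
contains no rational curves. Yet for odd $p$ its Kummer surface is unirational
\cite{Sh77b}, and so the map
\[
  A\times(A/\pm1)\to\Sym^2A,\qquad (a,\pm b)\mapsto\{a+b,a-b\}
\]
shows that $\Sym^2A$ is uniruled. Thus a proof that a surface has few rational
curves does not settle the question for its symmetric powers.

Our main result (Theorem \ref{thm:main}) is that even this weak form of the
conjecture fails. \emph{Over every algebraically closed field of characteristic
$p>0$ other than $\overline{\bF}_p$, there is a simply connected supersingular
surface $X$ such that $\Sym^nX$ is not uniruled for any $n\geq1$.} Equivalently,
no Hilbert scheme of points on $X$ is uniruled. We are not aware of an earlier
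treatment of this question.

The examples are explicit. They are Dolgachev surfaces \cite{Dolgachev}, that
is, torsors under a rational elliptic surface which have two multiple fibers of
coprime multiplicities. Coprimality makes $X$ simply connected, and the
rationality of the Jacobian makes it supersingular. When the two multiple fibers
collide, a new component
\[
  S=(E\times C)/G
\]
appears, where $E$ is an elliptic curve, $C$ is a cyclic cover of the line
branched at three points, and $G$ is a cyclic group acting freely. We arrange
that $\rH^2(E\times C)$ contains a class of slope zero. Because $G$ is abelian,
the $n$th external power of such a class descends to an \'etale cover of
$\Sym^nS$. It still has slope zero, so it prevents $\Sym^nS$ from being
uniruled, however large $n$ is. Since uniruledness is preserved by
specialization, $\Sym^nX$ is not uniruled either.

The general tools that we combine are known. The specialization principle goes
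back to Matsusaka \cite{Matsusaka}. The slope obstruction comes from the
decomposition of the diagonal of Bloch and Srinivas \cite{BS}, as applied in
characteristic $p$ by Esnault \cite{Esnault}; Patakfalvi and Zdanowicz \cite{PZ}
use a form of it to exclude uniruledness. \'Etale covers of Hilbert schemes of
Enriques and bielliptic surfaces were studied by Oguiso and Schr\"oer \cite{OS}.

Our method needs a transcendental parameter, so it gives no examples over
$\overline{\bF}_p$. It also says nothing about K3 surfaces of Artin invariant
ten.

\subsection{Outline of the paper}

Section \ref{sec:curves} contains the obstruction. We treat specialization in
Section \ref{sec:specialization} and slopes in Section \ref{sec:slopes}, and we
apply the latter to symmetric powers in Section \ref{sec:abelian}.

In Section \ref{sec:surfaces} we construct the surfaces. Section
\ref{sec:torsors} gives a criterion for an elliptic surface to be simply
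connected and supersingular. Section \ref{sec:cyclic} provides the curve $C$ in
each characteristic, and Section \ref{sec:dihedral} describes $X$ and its
degeneration.

The main theorem is proved in Section \ref{sec:main}, along with a variant for
surfaces of general type. In Section \ref{sec:sha} we show that, for any bounded
range of $n$ and odd $p$, there are examples with no multiple fibers.

\begin{Remark}
Throughout, $p$ is a prime, which may be $2$ except in Section \ref{sec:sha}. We
put $k=\overline{\bF}_p$ and $R=k[\varpi]_{(\varpi)}$, and we let $K$ be an
algebraically closed extension of $k(\varpi)$. Every algebraically closed field
of characteristic $p$ other than $k$ can serve as $K$. Varieties are integral,
fundamental groups are \'etale, and the maps in the definitions of unirational
and uniruled varieties may be inseparable.
\end{Remark}

\section{Rational curves}\label{sec:curves}

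\subsection{Specialization}\label{sec:specialization}

A variety $V$ over an algebraically closed field is \emph{uniruled} if there is
a dominant rational map $T\times\bP^1\dashrightarrow V$ with
$\dim T=\dim V-1$. This property is birational, it is unaffected by extension of
algebraically closed fields, and it passes to the target of a dominant
generically finite map. We will use the following standard facts
\cite[Sections II.2 and IV.1]{Kollar}.
\begin{enumerate}
\item A projective variety $V$ is uniruled if and only if there is an integer
  $e$ such that every closed point of $V$ lies on a rational curve of degree at
  most $e$. It suffices that this hold for the closed points of a dense open
  subset.
\item In a projective scheme over a discrete valuation ring, a rational curve on
  the generic fiber specializes to a union of rational curves with the same
  total degree.
\end{enumerate}

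\begin{Lemma}\label{lem:etale}
Let $W\to V$ be a finite \'etale morphism of projective varieties. If $V$ is
uniruled, then so is $W$.
\end{Lemma}
\begin{proof}
Polarize $W$ by the pullback of an ample class on $V$. As $\bP^1$ is simply
connected, a morphism $\bP^1\to V$ through the image of a point $w\in W$ lifts
to a morphism through $w$ of the same degree. Now apply (1).
\end{proof}

\begin{Definition}
A \emph{model} of a variety $X$ over $K$ is a smooth quasi-projective
$R$-scheme $\cU$ such that $\cU_K$ is irreducible and birational to $X$.
\end{Definition}

Note that a model need not be proper.

\begin{Lemma}\label{lem:specialization}
If $\cU$ is a model of a uniruled variety, then every irreducible component of
$\cU_k$ is uniruled.
\end{Lemma}
\begin{proof}
We may replace $R$ by its completion, and $K$ by an algebraic closure of
$k((\varpi))$. Let $\mathcal X$ be the closure of $\cU$ in a projective space
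over $R$. Then $\mathcal X_K$ is uniruled; choose $e$ for it as in (1).

Let $S$ be a component of $\cU_k$. It is open in $\mathcal X_k$. By smoothness,
any $s\in S(k)$ lifts to an $R$-point of $\cU$, whose generic point lies on a
rational curve of degree at most $e$. This curve is defined over a finite
extension of $k((\varpi))$. Specializing it, we find by (2) a rational curve of
degree at most $e$ in $\mathcal X_k$ through $s$. It meets the open set $S$, and
hence lies in the closure of $S$. By (1), this closure is uniruled.
\end{proof}

\begin{Proposition}\label{prop:specialization}
Let $\cU$ be a model of a projective surface $X$ over $K$, and let
$S_1,\dots,S_N$ be the components of $\cU_k$. Let $n=n_1+\dots+n_N\geq1$ with
$n_i\geq0$. If $\Sym^nX$ is uniruled, then so is $\prod_i\Sym^{n_i}S_i$.
\end{Proposition}
\begin{proof}
Remove the diagonals from the $n$th fiber power of $\cU$ over $R$. The group
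$\mathfrak S_n$ acts freely on what remains, so the quotient is smooth and
quasi-projective over $R$, and its formation commutes with base change. It is
therefore a model of $\Sym^nX$. One component of its special fiber is birational
to $\prod_i\Sym^{n_i}S_i$, and we apply Lemma \ref{lem:specialization}.
\end{proof}

\subsection{Slopes}\label{sec:slopes}

For a smooth projective variety $V$ over $k$, we write $\rH^i(V)$ for
crystalline cohomology with $p$ inverted. This is a Weil cohomology theory with
values in $F$-isocrystals (see \cite{GM} for cycle classes). The slopes of
$\rH^i(V)$ lie in $[0,i]$. If $V$ is a curve, the multiplicity of the slope zero
in $\rH^1(V)$ is its $p$-rank, which is positive exactly when the Cartier
operator on $\rH^0(V,\Omega^1_V)$ is not nilpotent.

We will need the argument of \cite{BS,Esnault} in the following equivariant
form.

\begin{Proposition}\label{prop:slopes}
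Let a finite group $N$ act on a smooth projective variety $V$ of dimension
$r\geq2$ over $k$. If $V/N$ is uniruled, then every slope of $\rH^r(V)^N$ is at
least $1$.
\end{Proposition}
\begin{proof}
Let $\pi\colon V\to W=V/N$ be the quotient map. Choose an ample effective
Cartier divisor on $W$, and let $Z\subset V$ be its reduced preimage. Let
$\Omega$ be an algebraic closure of $k(V)$, and let $\eta\in V(\Omega)$ be the
generic point. The point $\pi(\eta)$ lies on a rational curve in $W_\Omega$, and
this curve meets the ample divisor. Hence $[\pi(\eta)]=[\pi(z)]$ in
$\CH_0(W_\Omega)$ for some $z\in Z(\Omega)$. The map $\pi_*$ is injective on
$\CH_0(V_\Omega)_\bQ^N$ by \cite[Example 1.7.6]{Fulton}, so
\[
  \sum_{g\in N}[g\eta]=\sum_{g\in N}[gz]\quad\text{in }\CH_0(V_\Omega)_\bQ.
\]
The left side thus vanishes on $(V\setminus Z)_\Omega$. Algebraic field
extensions are injective on rational Chow groups, so it vanishes already on
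$(V\setminus Z)_{k(V)}$. Spreading out and using the localization sequence, we
obtain a divisor $Z'\subset V$ and an equality
\[
  \sum_{g\in N}[\text{graph of }g]=\gamma+\gamma'
  \quad\text{in }\CH_r(V\times V)_\bQ,
\]
where $\gamma$ is supported on $V\times Z$ and $\gamma'$ is supported on
$Z'\times V$.

By \cite{deJong} there are surjections $\widetilde Z\to Z$ and
$\widetilde Z'\to Z'$ from smooth projective schemes of pure dimension $r-1$.
With rational coefficients, $\gamma$ lifts to $V\times\widetilde Z$ and
$\gamma'$ lifts to $\widetilde Z'\times V$. The endomorphisms $\gamma^*$ and
$\gamma'^*$ of the $F$-isocrystal $\rH^r(V)$ therefore factor through
\[
  \rH^r(\widetilde Z)\quad\text{and}\quad\rH^{r-2}(\widetilde Z')(-1)
\]
respectively. The slopes of the second are at least $1$. By Poincar\'e duality,
the slopes of the first have the form $r-1-\lambda$ with $\lambda$ a slope of
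$\rH^{r-2}(\widetilde Z)$, so they are also at least $1$. It follows that
$\sum_gg^*$ kills the part of $\rH^r(V)$ of slope less than $1$. On invariant
classes this operator is multiplication by $|N|$, which gives the result.
\end{proof}

\subsection{Abelian covers of symmetric powers}\label{sec:abelian}

The next proposition is what allows us to treat all symmetric powers at once.

\begin{Proposition}\label{prop:abelian}
Let a finite abelian group $G$ act freely on a smooth projective surface $Y$
over $k$, and let $S=Y/G$. If $\lambda$ is a slope of $\rH^2(Y)$ and
$n\lambda<1$, then $\Sym^nS$ is not uniruled. In particular, if $0$ is a slope
of $\rH^2(Y)$, then no symmetric power of $S$ is uniruled.
\end{Proposition}
\begin{proof}
The group $G^n\rtimes\mathfrak S_n$ acts on $Y^n$ with quotient $\Sym^nS$.
Because $G$ is abelian, the map
\[
  G^n\rtimes\mathfrak S_n\to G,\qquad
  ((g_1,\dots,g_n),\sigma)\mapsto g_1\cdots g_n
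\]
is a homomorphism. Let $N$ be its kernel, and put $W=Y^n/N$. Then $G$ acts on
$W$ with quotient $\Sym^nS$.

We claim that this action is free. It is enough to show that $N$ contains the
stabilizer of each closed point $(y_i)\in Y^n$. If $((g_i),\sigma)$ fixes this
point, then $y_i=g_iy_{\sigma^{-1}(i)}$ for all $i$. The product of the $g_i$
along any cycle of $\sigma$ then fixes a point of $Y$, and so is trivial.
Multiplying over the cycles gives $g_1\cdots g_n=1$, as claimed. Thus
$W\to\Sym^nS$ is finite \'etale.

After extending the field of coefficients, we may choose an eigenvector $\xi$
for $G$ in the slope $\lambda$ part of $\rH^2(Y)$. Under the K\"unneth
isomorphism, $\xi^{\otimes n}$ is a nonzero element of the slope $n\lambda$ part
of $\rH^{2n}(Y^n)$. It is fixed by $\mathfrak S_n$, since $\xi$ has even degree,
and by every $(g_i)$ with product $1$. Hence $n\lambda$ is a slope of
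$\rH^{2n}(Y^n)^N$. By Proposition \ref{prop:slopes}, $W$ is not uniruled, and by
Lemma \ref{lem:etale} neither is $\Sym^nS$.
\end{proof}

\begin{Remark}
The surface $S$ may well be supersingular, as it will be in our application. In
that case $G$ acts on $\xi$ through a nontrivial character, and the obstruction
is not visible in the cohomology of $\Sym^nS$ itself.
\end{Remark}

\section{Elliptic surfaces}\label{sec:surfaces}

\subsection{Torsors with at most two multiple fibers}\label{sec:torsors}

By an \emph{elliptic surface} we mean a smooth projective surface $X$ with a
relatively minimal fibration $X\to\bP^1$ whose generic fiber is smooth of genus
one. Its \emph{Jacobian} $J\to\bP^1$ is the elliptic surface attached to the
Jacobian of the generic fiber. We say that $X$ is \emph{locally trivial} at a
closed point $t\in\bP^1$ if its generic fiber has a point over the completion of
the function field at $t$. In this case $X_t\cong J_t$, by the uniqueness of
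minimal models. In particular, $X_t$ then has a component of multiplicity one.
We refer to \cite[Chapter V]{CD} for background.

\begin{Proposition}\label{prop:torsors}
Let $X$ be an elliptic surface over $K$ whose Jacobian $J$ has a fiber of
additive type. Suppose that $X$ is locally trivial away from two points
$t_1,t_2$, that each $J_{t_i}$ is smooth, and that $X_{t_i}=m_iF_i$ with $F_i$
smooth of genus one. Suppose that $m_1,m_2\geq1$ are coprime to each other and
to $p$. Then $X$ is simply connected, and
\[
  b_2(X)=b_2(J),\qquad\rho(X)=\rho(J).
\]
In particular, if $J$ is unirational, then $X$ is supersingular.
\end{Proposition}
\begin{proof}
Let $X'\to X$ be a connected finite \'etale Galois cover with group $H$. The
surface $X$ has a fiber of additive type, and such a fiber is simply connected.
By \cite[Expos\'e X, Th\'eor\`eme 2.1]{SGA1}, the cover is trivial over the
complete local ring of $\bP^1$ at the corresponding point. It is therefore
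trivial on the geometric generic fiber. Consequently, in the Stein factorization
$X'\to B\to\bP^1$, the cover $B\to\bP^1$ is Galois with group $H$.

The ramification index $e_t$ of $B$ over a point $t$ divides the multiplicity of
every component of $X'_t$. Since $X'\to X$ is \'etale, it also divides the
multiplicity of every component of $X_t$. Thus $e_{t_i}$ divides $m_i$, and
$e_t=1$ for all other $t$. The cover is tame, and the Riemann--Hurwitz formula
reads
\[
  2g(B)-2=-\frac{|H|}{e_{t_1}}-\frac{|H|}{e_{t_2}}.
\]
This forces $e_{t_1}=e_{t_2}=|H|$. As $m_1$ and $m_2$ are coprime, $H$ is
trivial. So $X$ is simply connected. The same argument applies to $J$.

The Euler number of an elliptic surface is the sum over $t$ of the Euler number
of the fiber at $t$ and the Swan conductor at $t$ of the first $\ell$-adic
cohomology of the generic fiber. These terms agree for $X$ and $J$. Both
surfaces have $b_1=0$, so $b_2(X)=b_2(J)$. Restricting divisors to the generic
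fiber shows that the Picard number of either surface is
\[
  2+\sum_t(n_t-1)+r,
\]
where $n_t$ is the number of components of the fiber at $t$ and $r$ is the
Mordell--Weil rank of $J$. These terms agree as well. The last assertion follows
because unirational surfaces are supersingular \cite{Sh74}.
\end{proof}

\subsection{Cyclic covers of positive $p$-rank}\label{sec:cyclic}

We next look for a cyclic cover of the line with three branch points and
positive $p$-rank, two of whose ramification indices are coprime.

\begin{Definition}
A triple $(q,a,b)$ is \emph{admissible} if $q$ is a power of $p$ and $a,b$ are
positive integers such that
\begin{enumerate}
\item $a+b<q-1$,
\item $\binom{a+b}{a}$ is prime to $p$, and
\item the orders $m_1$ and $m_2$ of $a$ and $b$ in $\bZ/(q-1)$ are coprime.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:admissible}
An admissible triple exists for every prime $p$.
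\end{Lemma}
\begin{proof}
By Kummer's theorem, condition (2) says that no carry occurs when $a$ and $b$
are added in base $p$.

If $p$ is odd, take $q=p^3$, $a=(p^3-1)/2$, and $b=(p^2-1)/2$. Then (1) holds,
and every digit of $a$ and $b$ is at most $(p-1)/2$. We have
\[
  \frac{a}{q-1}=\frac12,\qquad\frac{b}{q-1}=\frac{(p+1)/2}{p^2+p+1},
\]
so that $m_1=2$ and $m_2=p^2+p+1$, which is odd.

If $p=2$, take $q=256$, $a=85$, and $b=42$. The binary expansions of $a$ and $b$
are $1010101$ and $0101010$, their sum is $127$, and $(m_1,m_2)=(3,85)$.
\end{proof}

Fix an admissible triple, and put
\[
  m=m_1m_2,\qquad c=\frac{ma}{q-1},\qquad d=\frac{mb}{q-1}.
\]
Then $m$ divides $q-1$, and $c$ and $d$ are positive integers with $c+d<m$.
Their orders in $\bZ/m$ are $m_1$ and $m_2$, so together they generate $\bZ/m$.
The equation
\begin{equation}\label{eq:C}
  v^m=x^c(x-1)^d
\end{equation}
therefore defines an irreducible curve over $k$. Let $C$ be its smooth
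projective model. The group $G=\mu_m(k)$ acts on $C$ by scaling $v$.

\begin{Lemma}\label{lem:prank}
The curve $C$ has positive $p$-rank.
\end{Lemma}
\begin{proof}
Consider the differential
\[
  \theta=\frac{v\,dx}{x(x-1)}.
\]
It is regular away from the points over $0$, $1$, and $\infty$. Over $0$ and
$1$, the form $dx/(x(x-1))$ has simple poles and $v$ vanishes. Over $\infty$,
the form $dx/x$ has simple poles, and $v/(x-1)$ vanishes because $c+d<m$. So
$\theta$ is regular everywhere.

From (\ref{eq:C}) we get $v^{q-1}=x^a(x-1)^b$, and hence
\[
  \theta=\left(\frac{v}{x(x-1)}\right)^{q}x^{q-1-a}(x-1)^{q-1-b}\,dx.
\]
Write $q=p^f$, and let $\mathcal C$ be the Cartier operator. Then $\mathcal C^f$
sends $x^{q-1}dx$ to $dx$, and kills $x^jdx$ unless $q$ divides $j+1$. The
polynomial $x^{q-1-a}(x-1)^{q-1-b}$ has degree less than $2q-1$, so only its
coefficient of $x^{q-1}$ contributes. Since
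$(1-x)^{q-1-b}=(1-x^q)(1-x)^{-1-b}$, this coefficient is $\pm\binom{a+b}{a}$.
Thus $\mathcal C^f\theta$ is a nonzero multiple of $\theta$, and $\mathcal C$ is
not nilpotent.
\end{proof}

\subsection{Colliding multiple fibers}\label{sec:dihedral}

We keep the notation of Section \ref{sec:cyclic}. Put $\epsilon=\varpi^m$ and
$h(y)=y^c(y-\epsilon)^d$. Let $D$ be the smooth projective curve over
$k(\varpi)$ defined by
\[
  z^m=\frac{h(y)}{h(1-y)}.
\]
It is a geometrically irreducible tame $G$-cover of the $y$-line, branched at
the four points $0,\epsilon,1,1-\epsilon$. It carries the involution
\[
  \iota(y,z)=(1-y,z^{-1}),
\]
which acts on $G$ by inversion. Let $\Gamma=G\rtimes\langle\iota\rangle$ be the
resulting dihedral group. The quotient $D/\Gamma$ is the projective line with
coordinate $t=y(1-y)$.

Choose an ordinary elliptic curve $E$ over $k$ and an embedding
$G\hookrightarrow E(k)$. We let $G$ act on $E$ by translations and $\iota$ by
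$-1$. This defines an action of $\Gamma$ on $E$.

\begin{Definition}\label{def:X}
We let $X\to\bP^1$ be the elliptic surface over $K$ with the same generic fiber
as $(E_K\times D_K)/\Gamma\to D_K/\Gamma$.
\end{Definition}

\begin{Proposition}\label{prop:invariants}
The surface $X$ is simply connected and supersingular. It has Kodaira dimension
one, and $\rH^1(X,\cO_X)=\rH^2(X,\cO_X)=0$.
\end{Proposition}
\begin{proof}
Translations act trivially on the Jacobian of $E$. The Jacobian $J$ of $X$ is
therefore birational to $(E_K\times\bP^1_y)/\iota$, where $\bP^1_y$ is the
$y$-line. The projection of this surface to $E_K/\pm1\cong\bP^1$ has a smooth
conic as generic fiber, so $J$ is rational by Tsen's theorem.

We check the hypotheses of Proposition \ref{prop:torsors}. Let $w\in D(K)$ lie
over $t_0\in\bP^1(K)$, and let $\Gamma_w$ be its stabilizer. Over the complete
local ring at $t_0$, the surface $X$ is the minimal model of
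\[
  (E\times\Spec\widehat{\cO}_{D_K,w})/\Gamma_w.
\]
There are three cases.
\begin{enumerate}
\item The point $t_0$ is $t_1=0$ or $t_2=\epsilon(1-\epsilon)$. Then $\Gamma_w$
  is the subgroup of $G$ of order $m_1$ or $m_2$ respectively. It acts freely on
  $E$, so the quotient is regular, with closed fiber $m_i\cdot(E_K/\Gamma_w)$.
  The double cover $\bP^1_y\to\bP^1$ is \'etale over $t_i$, so $J_{t_i}$ is
  smooth.
\item The point $t_0$ is a branch point of $\bP^1_y\to\bP^1$. This means that
  $t_0=\infty$, or that $p$ is odd and $t_0=1/4$. The map $D_K\to\bP^1_y$ is
  \'etale at $w$, so $\Gamma_w$ is generated by an involution outside $G$. This
  acts on $E$ by $P\mapsto P_0-P$ for some $P_0$, and so has a fixed point.
  Hence $X$ is locally trivial at $t_0$. The generic fiber of $J$ is here a
  ramified quadratic twist of $E$, so $J_{t_0}$ is of additive type.
\item For every other $t_0$ the group $\Gamma_w$ is trivial, and $X$ is locally
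  trivial.
\end{enumerate}
By Proposition \ref{prop:torsors}, $X$ is simply connected and supersingular,
and $b_2(X)=10$.

Noether's formula now gives $\chi(\cO_X)=1$. The multiple fibers are tame, since
$p\nmid m$. If $F$ is a general fiber, the canonical bundle formula \cite{BM}
gives
\[
  K_X=-F+(m_1-1)F_1+(m_2-1)F_2.
\]
This divisor is not effective, so $\rH^2(X,\cO_X)=0$, and then
$\rH^1(X,\cO_X)=0$. It is numerically equivalent to $(1-1/m_1-1/m_2)F$. The
coefficient is positive, because $m_1$ and $m_2$ are coprime and greater than
$1$. Thus the Kodaira dimension is one.
\end{proof}

The points $t_1$ and $t_2$ coincide modulo $\varpi$. We obtain the component
that we need by rescaling the base so as to separate them.

\begin{Proposition}\label{prop:model}
The surface $X$ has a model whose special fiber is birational to
$(E\times C)/G$.
\end{Proposition}
\begin{proof}
Put $s=t/\epsilon$, $x=y/\epsilon$, and $v=z/\varpi^{c+d}$. In the function
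field of $D$ we have
\[
  s=x(1-\epsilon x),\qquad
  v^m=\frac{x^c(x-1)^d}{(1-\epsilon x)^c(1-\epsilon-\epsilon x)^d}.
\]
Modulo $\varpi$, the first equation becomes $s=x$ and the second becomes
(\ref{eq:C}). The ring $R[x]_{(\varpi)}[v]$ is therefore a discrete valuation
ring in the function field of $D$, with uniformizer $\varpi$ and residue field
$k(C)$. It dominates $R[s]_{(\varpi)}$, and the extension $k(C)/k(s)$ of residue
fields is separable of degree $m$. So the Galois cover $D\to\bP^1$ is unramified
over $R[s]_{(\varpi)}$, and the decomposition group of our valuation has order
$m$. This group contains $G$, and hence equals $G$.

It follows that there is an open subscheme $\mathcal T\subset\Spec R[s]$,
meeting the special fiber, whose normalization $\mathcal D$ in the function
field of $D$ is an \'etale $\Gamma$-torsor over $\mathcal T$. The special fiber
of $\mathcal D$ has two components, which are exchanged by $\iota$. One of them
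is $G$-equivariantly isomorphic to a dense open subset $C^\circ\subset C$. The
group $\Gamma$ acts freely on $E\times_k\mathcal D$, so the quotient
$(E\times_k\mathcal D)/\Gamma$ is a model of $X$. Its special fiber is
$(E\times C^\circ)/G$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Symmetric powers and Shioda's conjecture}\label{sec:main}

We can now prove the main result.

\begin{Theorem}\label{thm:main}
Let $K$ be an algebraically closed field of characteristic $p>0$ which is not
algebraic over $\bF_p$. There is a simply connected supersingular elliptic
surface $X$ over $K$, with $\rH^1(X,\cO_X)=\rH^2(X,\cO_X)=0$, such that
$\Sym^nX$ is not uniruled for any $n\geq1$.
\end{Theorem}
\begin{proof}
Choose an admissible triple by Lemma \ref{lem:admissible}, and let $X$ be as in
Definition \ref{def:X}. By Proposition \ref{prop:invariants}, only the last
assertion remains to be shown.

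The group $G$ is abelian, and it acts freely on $E\times C$ because it acts
freely on $E$. Let $S$ be the quotient. Zero is a slope of $\rH^1(E)$, since $E$
is ordinary, and of $\rH^1(C)$, by Lemma \ref{lem:prank}. Hence it is a slope of
$\rH^2(E\times C)$. By Proposition \ref{prop:abelian}, no symmetric power of $S$
is uniruled. By Propositions \ref{prop:model} and \ref{prop:specialization}, the
same is true of $X$.
\end{proof}

In particular, no Hilbert scheme of points on $X$ is unirational or rationally
connected.

\begin{Remark}
If $p\equiv1\pmod6$, then the triple $(p,(p-1)/2,(p-1)/3)$ is admissible. In
this case $X$ has multiple fibers of multiplicities $2$ and $3$, as in
Dolgachev's classical example, and $S$ is a bielliptic surface.
\end{Remark}

\begin{Corollary}
Over the same fields, there is a simply connected supersingular surface of
general type none of whose symmetric powers is uniruled.
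\end{Corollary}
\begin{proof}
Let $X$ be as in Theorem \ref{thm:main}, let $L$ be a sufficiently ample line
bundle on $X$, and let $\sigma$ be a general section of $L^{p}$. The critical
points of $\sigma$ are nondegenerate \cite[Section V.5]{Kollar}. The purely
inseparable cover of $X$ obtained by extracting a $p$th root of $\sigma$
therefore has only singularities of type $A_{p-1}$. Let $Z$ be its minimal
resolution. The canonical bundle of $Z$ is the pullback of
$\omega_X\otimes L^{p-1}$, so $Z$ is of general type.

The map $Z\to X$ is a contraction of chains of rational curves followed by a
universal homeomorphism. Hence $Z$ is simply connected, and its second
$\ell$-adic cohomology is spanned by that of $X$ and by the exceptional curves.
So $Z$ is supersingular. Finally, $\Sym^nZ\to\Sym^nX$ is dominant and
generically finite, so $\Sym^nZ$ is not uniruled.
\end{proof}

\subsection{Surfaces without multiple fibers}\label{sec:sha}

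We close by considering elliptic surfaces that are locally trivial everywhere.
These are classified by the Tate--Shafarevich group of the Jacobian, which in
characteristic $p$ can contain additive one-parameter families. Such families
were noticed by Artin \cite{Artin}, and for K3 surfaces they were developed by
Bragg and Lieblich \cite{BL}. We will write one down explicitly and let its
parameter tend to infinity. The components that appear give no class of slope
zero, but there can be arbitrarily many of them.

\begin{Theorem}\label{thm:sha}
Suppose that $p$ is odd, and let $N\geq1$. There is a simply connected
supersingular elliptic surface $Y$ over $K$ such that
\begin{enumerate}
\item $Y$ is locally trivial at every point,
\item the Jacobian of $Y$ is unirational, and
\item $\Sym^nY$ is not uniruled for $1\leq n\leq N$.
\end{enumerate}
\end{Theorem}
\begin{proof}
We first choose the Jacobian. Let
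\[
  y^2=x^3+\alpha_2x^2+\alpha_4x+\alpha_6
  \quad\text{and}\quad
  y^2=x^3+\beta_2x^2+\beta_4x+\beta_6
\]
be a supersingular and an ordinary elliptic curve over $k$, respectively. After
translating $x$ in the second equation, we may assume that
$\beta_6\neq\alpha_6$. Let $\mathcal E$ be the Weierstrass family over
$\bP^1_k$ with coefficients
\[
  a_i=\alpha_it^i+(\beta_i-\alpha_i)t\in\rH^0(\bP^1,\cO(i)),\qquad i=2,4,6.
\]
This is a rational surface. Its fiber is of type II at $0$, ordinary at $1$, and
smooth and supersingular at $\infty$. Thus its discriminant $\Delta$ is a
polynomial of degree $12$, and its Hasse invariant
$A\in\rH^0(\bP^1,\cO(p-1))$ is a nonzero polynomial of degree at most $p-2$.

Choose a power $q$ of $p$ with $q\geq(p-1)(2N+12)$. Let $\mathcal E^{(q)}$ be
the family with coefficients $a_i^q$, and let $J$ be the associated elliptic
surface. The relative Frobenius $\mathcal E\to\mathcal E^{(q)}$ is an isogeny on
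generic fibers. So $J$ is unirational, and it has an additive fiber at $0$.

We next construct the twist. Over the locus where $\Delta\neq0$, let $H$ be the
kernel of the Verschiebung $\mathcal E^{(q)}\to\mathcal E^{(q/p)}$. It is
Cartier dual to the kernel of Frobenius on $\mathcal E^{(q/p)}$, whose Hasse
invariant is $A^{q/p}$. Hence $H$ is the kernel of the homomorphism of vector
groups
\[
  \cO(q/p)\to\cO(q),\qquad z\mapsto z^p-A^{q/p}z
\]
(see \cite[Section 1]{AM}). Every $w\in K[t]$ of degree at most $q$ thus defines
an $H$-torsor
\begin{equation}\label{eq:torsor}
  z^p-A^{q/p}z=w
\end{equation}
over this locus, and so a torsor under $\mathcal E^{(q)}$.

Let $w_0\in k[t]$ be a nonzero polynomial of least degree such that
\begin{equation}\label{eq:vanishing}
  (p-1)\ord_{t_0}(w_0)>q\ord_{t_0}(A)
\end{equation}
at every zero $t_0$ of $\Delta$. It has no other zeros, and
\[
  \deg w_0\leq\frac{q(p-2)}{p-1}+12\leq q-2N.
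\]
Choose distinct points $t_1,\dots,t_N\in k$ at which $A\Delta\neq0$, and put
$P=\prod_i(t-t_i)$. We take $w=w_0P^2/\varpi^2$, and we let $Y$ be the elliptic
surface over $K$ attached to the resulting torsor. Its Jacobian is $J_K$, which
proves (2).

At a point where $\Delta\neq0$, including $\infty$, our torsor extends to a
torsor under an elliptic curve over the complete local ring, and so is trivial
there. At a zero of $\Delta$, substituting $z=wA^{-q/p}z'$ in
(\ref{eq:torsor}) gives
\[
  w^{p-1}A^{-q}z'^p-z'=1.
\]
By (\ref{eq:vanishing}) the leading coefficient vanishes at this point, so there
is a solution by Hensel's lemma. This proves (1). Proposition
\ref{prop:torsors}, with $m_1=m_2=1$, now shows that $Y$ is simply connected and
supersingular.

It remains to prove (3). Write $P'$ for the derivative of $P$, and consider the
smooth $R$-scheme
\[
  \mathcal B=\Spec R[t,u,(A\Delta P')^{-1}]/(P-\varpi u).
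\]
Its generic fiber is open in the $t$-line. Its special fiber is a disjoint union
of $N$ copies of the $u$-line, one for each $t_i$. The equation
$z^p-A^{q/p}z=w_0u^2$ extends (\ref{eq:torsor}) to an \'etale $H$-torsor
$\mathcal T\to\mathcal B$. The quotient
\[
  \cU=(\mathcal E^{(q)}\times_{\bP^1}\mathcal T)/H
\]
is finite \'etale over $\mathcal E^{(q/p)}\times_{\bP^1}\mathcal B$, and so is a
model of $Y$. The components of its special fiber are open subsets of the
surfaces
\[
  S_i=(\mathcal E^{(q)}_{t_i}\times C_i)/(\bZ/p),\qquad1\leq i\leq N,
\]
where $C_i$ is the smooth projective curve with equation
$z^p-A(t_i)^{q/p}z=w_0(t_i)u^2$. This curve has genus $(p-1)/2\geq1$, and the
group $\bZ/p$ acts on the first factor by translations. For $n\leq N$, the
variety $S_1\times\dots\times S_n$ therefore has an \'etale cover which is a
product of curves of positive genus. By Lemma \ref{lem:etale} it is not
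uniruled, and Proposition \ref{prop:specialization} gives (3).
\end{proof}

\begin{Question}
Is there a surface as in Theorem \ref{thm:main} over $\overline{\bF}_p$? Is
there one without multiple fibers?
\end{Question}

\begin{thebibliography}{99}

\bibitem{Artin}
M.~Artin.
\newblock Supersingular $K3$ surfaces.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 7:543--567, 1974.

\bibitem{AM}
M.~Artin and J.~S. Milne.
\newblock Duality in the flat cohomology of curves.
\newblock {\em Invent. Math.}, 35:111--129, 1976.

\bibitem{BS}
S.~Bloch and V.~Srinivas.
\newblock Remarks on correspondences and algebraic cycles.
\newblock {\em Amer. J. Math.}, 105:1235--1253, 1983.

\bibitem{BM}
E.~Bombieri and D.~Mumford.
\newblock Enriques' classification of surfaces in char.~$p$, II.
\newblock In {\em Complex analysis and algebraic geometry}, pages 23--42.
  Iwanami Shoten, Tokyo, 1977.

\bibitem{BL}
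D.~Bragg and M.~Lieblich.
\newblock Twistor spaces for supersingular K3 surfaces.
\newblock arXiv preprint, 2018.

\bibitem{Church}
B.~Church.
\newblock Obstructions to unirationality for product-quotient surfaces over
  $\overline{\bF}_p$.
\newblock arXiv preprint, 2025.

\bibitem{CD}
F.~Cossec and I.~Dolgachev.
\newblock {\em Enriques surfaces I}.
\newblock Progress in Mathematics 76. Birkh\"auser, Boston, 1989.

\bibitem{deJong}
A.~J. de~Jong.
\newblock Smoothness, semi-stability and alterations.
\newblock {\em Publ. Math. IH\'ES}, 83:51--93, 1996.

\bibitem{Dolgachev}
I.~Dolgachev.
\newblock Algebraic surfaces with $q=p_g=0$.
\newblock In {\em Algebraic surfaces (C.I.M.E., Cortona, 1977)}, pages 97--215.
  Liguori, Naples, 1981.

\bibitem{Esnault}
H.~Esnault.
\newblock Varieties over a finite field with trivial Chow group of 0-cycles have
  a rational point.
\newblock {\em Invent. Math.}, 151:187--191, 2003.

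\bibitem{Fulton}
W.~Fulton.
\newblock {\em Intersection theory}.
\newblock Springer, Berlin, second edition, 1998.

\bibitem{GM}
H.~Gillet and W.~Messing.
\newblock Cycle classes and Riemann--Roch for crystalline cohomology.
\newblock {\em Duke Math. J.}, 55:501--538, 1987.

\bibitem{SGA1}
A.~Grothendieck.
\newblock {\em Rev\^etements \'etales et groupe fondamental (SGA 1)}.
\newblock Lecture Notes in Mathematics 224. Springer, Berlin, 1971.

\bibitem{Kollar}
J.~Koll\'ar.
\newblock {\em Rational curves on algebraic varieties}.
\newblock Springer, Berlin, 1996.

\bibitem{Matsusaka}
T.~Matsusaka.
\newblock Algebraic deformations of polarized varieties.
\newblock {\em Nagoya Math. J.}, 31:185--245, 1968.

\bibitem{Mumford}
D.~Mumford.
\newblock Rational equivalence of 0-cycles on surfaces.
\newblock {\em J. Math. Kyoto Univ.}, 9:195--204, 1969.

\bibitem{OS}
K.~Oguiso and S.~Schr\"oer.
\newblock Enriques manifolds.
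\newblock {\em J. Reine Angew. Math.}, 661:215--235, 2011.

\bibitem{PZ}
Zs.~Patakfalvi and M.~Zdanowicz.
\newblock Ordinary varieties with trivial canonical bundle are not uniruled.
\newblock {\em Math. Ann.}, 380:1767--1799, 2021.

\bibitem{Sh74}
T.~Shioda.
\newblock An example of unirational surfaces in characteristic $p$.
\newblock {\em Math. Ann.}, 211:233--236, 1974.

\bibitem{Sh77a}
T.~Shioda.
\newblock On unirationality of supersingular surfaces.
\newblock {\em Math. Ann.}, 225:155--159, 1977.

\bibitem{Sh77b}
T.~Shioda.
\newblock Some results on unirationality of algebraic surfaces.
\newblock {\em Math. Ann.}, 230:153--168, 1977.

\bibitem{Zou}
H.~Zou.
\newblock Rational multisections and unirationality of supersingular K3
  surfaces.
\newblock arXiv:2611.26115, 2026.

\end{thebibliography}

\end{document}
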